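# Improved growth bounds for diffusion-limited aggregation and the dielectric breakdown model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that diffusion-limited aggregation on $\mathbb Z^3$ has radius $O(n^{1/2})$, removing the logarithmic factor from the bounds of Kesten and Lawler. For the dielectric breakdown model on $\mathbb Z^3$ with parameter $0<\eta<1$, we lower the exponent $1/2$ of Losev and Smirnov to $(1+\eta)/(3+\eta)$. In the plane we prove the sharp discrete Makarov theorem, which they left open. We use it to remove the logarithm from their planar bound and to prove sublinear growth at the endpoint $\eta=2$.

## 1. Introduction

For finite $A\subset\mathbb Z^d$, let $\partial A$ be its outer vertex boundary and $\overline A=A\cup\partial A$. Let $\omega_F$ be harmonic measure from infinity on a finite set $F$. The dielectric breakdown model (DBM) with parameter $\eta>0$ starts from $A_0=\{0\}$. It forms $A_{n+1}$ by adding a site $x\in\partial A_n$, chosen with probability proportional to $\omega_{\overline{A_n}}(x)^\eta$.

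The case $\eta=1$ is diffusion-limited aggregation (DLA). We omit $\eta=0$, the Eden model, whose radius is classically of order $n^{1/d}$. Write $R_n=\max_{x\in A_n}|x|$.

### Previous results

For DLA, Kesten [K1, K2, K3] proved that almost surely $R_n=O(n^{2/(d+1)})$ for $d=2$ and $d\ge4$, and $R_n=O((n\log n)^{1/2})$ for $d=3$. Lawler [L1, §2.6] improved the last bound to $O(n^{1/2}(\log n)^{1/4})$. These are still the bounds recorded by Dembo and Junge [DJ] in October 2026.

For DBM, the best bounds I know of are those of Losev and Smirnov [LS]. The table compares orders of magnitude.

| Case | Previous bound on $R_n$ | This paper |
|---|---|---|
| $d=3$, $0<\eta<1$ | $n^{1/2}(\log n)^{1/4}$ [LS] | $n^{(1+\eta)/(3+\eta)}$ |
| $d=3$, $\eta=1$ | $n^{1/2}(\log n)^{1/4}$ [L1] | $n^{1/2}$ |
| $d=3$, $\eta>1$ | $\big(n(\log n)^{1/2}\big)^{\eta/(\eta+1)}$ [LS] | $\big(n(\log n)^{(\eta-1)/(2\eta-1)}\big)^{\eta/(\eta+1)}$ |
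| $d=2$, $0<\eta<2$ | $n^{2/(4-\eta)}(\log n)^{\alpha\lvert\eta-1\rvert/(4-\eta)}$ for some $\alpha>0$ [LS] | $n^{2/(4-\eta)}$ |
| $d=2$, $\eta=2$ | $n$ (trivial) | $n/\log n$ |

### New results

Each bound on $R_n$ below holds almost surely for all large $n$, with a deterministic constant $C=C(d,\eta)$.

**Theorem 1.** On $\mathbb Z^3$,
$$R_n\le C n^{\frac{1+\eta}{3+\eta}}\quad(0<\eta\le1),\qquad R_n\le C\Big(n(\log n)^{\frac{\eta-1}{2\eta-1}}\Big)^{\frac{\eta}{\eta+1}}\quad(\eta>1).$$
In particular, DLA on $\mathbb Z^3$ satisfies $R_n\le C\sqrt n$.

**Theorem 2.** On $\mathbb Z^d$ with $d\ge4$, we have $R_n\le Cn^{(1+\eta)/(d+\eta)}$ for $0<\eta\le1$, and $R_n\le Cn^{2\eta/(2\eta+d-1)}$ for $\eta>1$.

Thus Kesten's bound $n^{2/(d+1)}$ holds without correction in every dimension. As $\eta\downarrow0$, our exponents tend to the optimal value $1/d$.

**Theorem 3.** On $\mathbb Z^2$, we have $R_n\le Cn^{2/(4-\eta)}$ for $0<\eta<2$, and $R_n\le Cn/\log n$ for $\eta=2$.

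**Theorem 4.** There is an absolute constant $C$ such that every finite connected $F\subset\mathbb Z^2$ with at least two sites satisfies
$$\Big|\sum_{x\in F}\omega_F(x)\log\omega_F(x)+\log\operatorname{diam}F\Big|\le C.$$

Lawler [L2] proved this with error $O(\log\log\operatorname{diam}F)$. The bounded error is stated as believed but unproved in [LS, §2.2].

We do not improve the power of $n$ in the plane, or in $\mathbb Z^3$ for $\eta\ge1$. At $\eta=1$, Theorems 2 and 3 recover Kesten's bounds.

### Method

We run the model with one exponential clock per site. For $d\ge3$, the clocks bound the time integral of the Laplacian of the escape probability. It follows that an old piece of an arm screens a whole ball around itself. For DLA, an arm therefore screens its tip as a paraboloid would. In $\mathbb Z^3$ this lowers the escape probability at the tip from $(\log R)^{-1/2}$ to $(\log R)^{-1}$.

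Following ancestral paths is Kesten's idea. Bounding squares of harmonic measure by capacity increments is the idea of [LS], who credit Halsey. The screening estimate is modelled on the quadratic growth estimate for the obstacle problem. Theorem 4 comes from discretising the mean value property of the logarithm of the derivative of a conformal map, which also underlies Makarov's theorem.

**Notation.** We write $B(y,r)=\{x\in\mathbb Z^d:|x-y|\le r\}$. "Dyadic" means belonging to $\{1,2,4,\dots\}$. Constants $c,C$ depend only on $d$ and $\eta$. Standard random walk facts, including the discrete Harnack inequality, can be found in [LL].

## 2. Clocks and good sites

Put
$$\gamma=\frac1{1+\eta}\quad(\eta\le1),\qquad \gamma=\frac1{2\eta}\quad(\eta\ge1).$$
For $d\ge3$ and finite $F$, let $h_F(x)$ be the probability that simple random walk from $x$ never visits $F$, time $0$ included. For $x\in F$, let $e_F(x)$ be the probability that it never returns to $F$, and set $e_F=0$ off $F$. Then $\operatorname{Cap}F=\sum_xe_F(x)$ and $\omega_F=e_F/\operatorname{Cap}F$.

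### Continuous time

We construct a cluster $A(t)$, with $A(0)=\{0\}$, in which $x\in\partial A(t)$ is added at rate
$$p_t(x)=e_{\overline{A(t)}}(x)^\eta\quad(d\ge3),\qquad p_t(x)=\frac{\omega_{\overline{A(t)}}(x)^\eta}{\sum_y\omega_{\overline{A(t)}}(y)^\eta}\quad(d=2).$$
Both expressions vanish off $\partial A(t)$. Take independent mean-one exponential variables $(\xi_x)_{x\in\mathbb Z^d}$, and add $x$ when $\int_0^tp_s(x)\,ds$ reaches $\xi_x$. By memorylessness, the jump chain is DBM. By construction,
$$\int_0^\infty p_s(x)\,ds\le\xi_x\qquad\text{for every }x.\tag{1}$$

Put $N(t)=|A(t)|$, $\zeta_x=1+\xi_x^2$ and $\zeta(Q)=\sum_{x\in Q}\zeta_x$. List the sites in the order in which they enter $\overline{A(t)}$, breaking ties lexicographically. Each site is determined by the clocks of the earlier sites, so the listed clocks are i.i.d. By the strong law, almost surely
$$\zeta\big(\overline{A(t)}\big)\le CN(t)\qquad\text{for all large }t.\tag{2}$$

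### Good sites

Let $m=d/\gamma$, and let $K$ be a large constant. For dyadic $r$, call a site $z$ *$r$-bad* if $\zeta(B(y,r))>Kr^d$ for some $y\in B(z,r^m)$. Also call $z$ $1$-bad if $\xi_z<1/K$. A site is *bad* if it is $r$-bad for some $r$, and *good* otherwise.

If $z$ is good, then
$$\xi_z\ge1/K,\qquad \zeta(B(y,r))\le2^dK\big(r^d+|y-z|^\gamma\big)\quad\text{for all }y\in\mathbb Z^d,\ r\ge1.\tag{3}$$
To see the second bound, enlarge $r$ to the least dyadic number that is at least $\max(r,|y-z|^{1/m})$.

**Lemma 5.** One can choose $K$ so that almost surely, for all large $L$, every self-avoiding lattice path $z_1,\dots,z_L$ with $|z_1|\le L^{2/\gamma}$ has at most $L/10$ bad sites.

*Proof.* For $K\ge6\cdot3^d$ and every integer $k\ge1$, the $2k$-th moment bound for centred i.i.d. sums gives
$$\mathbb P\big(\zeta(B(y,r))>Kr^d\big)\le C_k(Kr^{d/2})^{-2k}.$$
Hence, given any $q$, we can choose $K$ so that $\mathbb P(z\text{ is }r\text{-bad})\le(2r)^{-q}$ for all dyadic $r$. This event depends only on the clocks in $B(z,2r^m)$.

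Suppose a path has more than $L/10$ bad sites. Then for some $r$, more than $L/(20r)$ of its sites are $r$-bad. Put $a_r=20r(9r^m)^d$ and $j_r=\lceil L/a_r\rceil$. We can greedily select $j_r$ of these sites at mutual distances greater than $4r^m$.

Fix $z_1$ and list the selected sites in path order. The list is determined by $dj_r$ integer coordinate increments whose absolute values sum to at most $L$. So the number of lists is at most
$$2^{dj_r}\binom{L+dj_r}{dj_r}\le\big(2e(1+a_r)\big)^{dj_r}\le(2r)^{C_1j_r},$$
where $C_1$ does not depend on $q$ or $K$. Enlarging $C_1$, we also have $L\le j_ra_r\le(2r)^{C_1j_r}$.

By independence, the probability that such a path starts at $z_1$ is at most
$$\sum_{r\text{ dyadic}}(2r)^{-(q-C_1)j_r}\le L^{-(q-C_1-1)/C_1}.$$
For large $q$ this is summable over $L$ and $|z_1|\le L^{2/\gamma}$. Apply Borel–Cantelli. ∎

Fix this $K$. From now on we work on the almost sure event on which (2) and the conclusion of Lemma 5 hold. Sections 3 and 4 are deterministic on that event.

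### The crossing path

The *parent* of an occupied site $x\ne0$ is its first occupied neighbour. For an integer $R\ge2$, let $T_R$ be the first time a site of norm at least $R$ is occupied.

Take the ancestral line of the site occupied at time $T_{2R}$. Let $z_0,\dots,z_L$ be its longest final segment contained in $\{|x|\ge R\}$. Then $|z_0|<R+1$ and $L\ge R$. The occupation times satisfy $T_R\le t_0<\dots<t_L=T_{2R}$, and
$$\xi_{z_i}=\int_{t_{i-1}}^{t_i}p_s(z_i)\,ds\qquad(1\le i\le L).\tag{4}$$
For large $R$, at least $9L/10$ of $z_1,\dots,z_L$ are good. Consequently,
$$\text{if all rates are at most }\psi\text{ during }[T_R,T_{2R}],\text{ then }\ T_{2R}-T_R\ge cR/\psi.\tag{5}$$

## 3. Mass and screening for $d\ge3$

Let $g(x)=a_d|x|^{2-d}+O(|x|^{-d})$ be the Green function, and write $g\nu(x)=\sum_yg(x-y)\nu(y)$. Recall that $ge_F=1-h_F$. For $r\ge1$ we have $\operatorname{Cap}B(y,r)\le Cr^{d-2}$, and $h_{B(y,r)}\ge c$ outside $B(y,3r)$.

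Let $\nu$ be a nonzero positive measure on a finite set $W$. Optional stopping and the symmetry of $g$ give, respectively,
$$g\nu(x)\le(1-h_W(x))\max_Wg\nu,\qquad \operatorname{Cap}F\ge\frac{\sum_x\nu(x)(1-h_F(x))}{\max g\nu}.\tag{6}$$

Abbreviate $h_t=h_{\overline{A(t)}}$, $e_t=e_{\overline{A(t)}}$ and $\kappa_t=\operatorname{Cap}\overline{A(t)}$. Then $h_t$ is nonincreasing in $t$ and $\kappa_t$ is nondecreasing. If $P$ denotes averaging over neighbours, then $(P-I)h_t=e_t$.

**Lemma 6.** If $(F_s)$ is an increasing family of sets with finite union $F$, then
$$\sum_x\sup_se_{F_s}(x)^2\le\operatorname{Cap}F.$$

*Proof.* List $F$ as $x_1,x_2,\dots$ in order of entrance, and put $E_j=\{x_1,\dots,x_j\}$. If $x_j\in F_s$ then $E_j\subset F_s$. Hence $\sup_se_{F_s}(x_j)\le e_{E_j}(x_j)$. By symmetry of $g$,
$$\operatorname{Cap}E_{j-1}=\sum_xe_{E_j}(x)\big(1-h_{E_{j-1}}(x)\big)=\operatorname{Cap}E_j-e_{E_j}(x_j)\,h_{E_{j-1}}(x_j).$$
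Since $h_{E_{j-1}}(x_j)\ge e_{E_j}(x_j)$, summing over $j$ proves the claim. ∎

By (1) and Hölder's inequality, for any finite set $Q$ and time interval $J$,
$$\sum_{x\in Q}\int_Je_s(x)\,ds\le\begin{cases}|J|^{1-1/\eta}\,\zeta(Q),&\eta\ge1,\\[4pt] \zeta(Q)^{\frac{1+\eta}2}\Big(\sum_{x\in Q}\sup_{s\in J}e_s(x)^2\Big)^{\frac{1-\eta}2},&\eta<1.\end{cases}\tag{7}$$
The first case uses Hölder in time and $\xi_x^{1/\eta}\le\zeta_x$. For the second, note that $\int_Je_s(x)\,ds\le\xi_x\sup_{s\in J}e_s(x)^{1-\eta}$. Then use Hölder in space and $\xi_x^{2/(1+\eta)}\le\zeta_x$.

**Proposition 7 (mass).** For all large $t$ and all $0<\tau\le t$, we have $N(t)\ge c\,\kappa_{t-\tau}\,\tau^{2\gamma}$.

*Proof.* Put $\kappa=\kappa_{t-\tau}$ and $Q=\overline{A(t)}$. For $\eta\ge1$, (2) and (7) give $\kappa\tau\le C\tau^{1-1/\eta}N(t)$, as required.

For $\eta<1$, split $[t-\tau,t]$ into the intervals $J_j$, $j\ge0$, on which $2^j\kappa\le\kappa_s<2^{j+1}\kappa$. By (2), (7) and Lemma 6,
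$$2^j\kappa|J_j|\le CN(t)^{\frac{1+\eta}2}(2^{j+1}\kappa)^{\frac{1-\eta}2}.$$
Summing the resulting bounds on $|J_j|$ gives $\tau\le C(N(t)/\kappa)^{(1+\eta)/2}$. ∎

The next proposition says that a site of age $\tau$ screens a ball of radius about $\tau^\gamma$.

**Proposition 8 (screening).** Let $0<\tau\le t$, $y\in A(t-\tau)$ and $w\ge1$. Suppose some good site $z$ satisfies $|y-z|^\gamma\le2w^2$. Then
$$\max_{B(y,w)}h_t\le C\big(w^{1/\gamma}/\tau\big)^{1/\eta}.$$

*Proof.* Put $H(s,v)=\max_{B(y,v)}h_s$. Let $s\ge t-\tau$ and $v\ge w$. Let $f$ be harmonic in $B(y,2v)$ and equal to $h_s$ outside this ball. Since $h_s$ is subharmonic, $h_s\le f$. Since $h_s(y)=0$,
$$f(y)=f(y)-h_s(y)\le\sum_{x\in B(y,2v)}g(x-y)e_s(x).$$
Harnack's inequality for $f$ now gives
$$H(s,v)\le C\sum_{r\le4v,\ r\text{ dyadic}}r^{2-d}\sum_{x\in B(y,r)}e_s(x).\tag{8}$$
By (3) and $d\ge3$,
$$r^{2-d}\zeta(B(y,r))\le C(r^2+w^2/r).\tag{9}$$

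If $\eta\ge1$, integrate (8) over $[t-\tau,t]$ with $v=w$. Then (7) and (9) give $\tau H(t,w)\le C\tau^{1-1/\eta}w^2$, which is the claim.

Now let $\eta<1$. Take $t-\tau\le s'<s''\le t$ and $Q=B(y,r)$. For $s\in[s',s'']$ and $x\in F_s:=\overline{A(s)}\cap Q$, let $b$ be the probability that the walk from $x$ leaves $B(y,3r)$ before returning to $F_s$. The strong Markov property gives
$$e_s(x)\le b\,H(s',4r),\qquad e_{F_s}(x)\ge cb.$$
So Lemma 6 yields
$$\sum_{x\in Q}\sup_{s\in[s',s'']}e_s(x)^2\le CH(s',4r)^2r^{d-2}.$$
Integrate (8) over $[s',s'']$ and apply (7) and (9):
$$(s''-s')H(s'',v)\le CH(s',16v)^{1-\eta}\sum_{r\le4v,\ r\text{ dyadic}}\Big(r^2+\frac{w^2}r\Big)^{\frac{1+\eta}2}\le Cv^{1+\eta}H(s',16v)^{1-\eta}.$$

Put $H_k=H(t-\tau+2^{-k}\tau,\,16^kw)$ and $a=w^{1+\eta}/\tau$. We have shown that $H_k\le C\,512^ka\,H_{k+1}^{1-\eta}$. Now iterate, using $H_k\le1$, $\sum_{k\ge0}(1-\eta)^k=1/\eta$ and $\sum_kk(1-\eta)^k<\infty$. This gives $H_0\le Ca^{1/\eta}$. ∎

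### Proof of Theorem 2

Let $d\ge4$ and let $R$ be large. All rates are at most $1$, so $T_{2R}-T_R\ge cR$ by (5). Put $w=c_0R^\gamma$, with $c_0$ a small constant.

For each integer $0\le j\le R/(5w)$, the cluster $A(T_R)$ contains a self-avoiding path of $\lfloor w\rfloor$ sites whose norms are all within $w$ of $4jw$. By Lemma 5, this path contains a good site $y_j$. Proposition 8 with $y=z=y_j$ gives $h_{T_{2R}}\le1/2$ on $B(y_j,w)$, provided $c_0$ is small enough.

Let $\nu$ be the sum of the uniform probability measures on these balls. Since $d\ge4$,
$$g\nu(x)\le C\sum_j\big(w+\big||x|-4jw\big|\big)^{2-d}\le Cw^{2-d}.$$
By (6), $\kappa_{T_{2R}}\ge cRw^{d-3}$. Proposition 7 on $[T_{2R},T_{4R}]$ now gives
$$N(T_{4R})\ge cR^{1+(d-1)\gamma}.$$
Take $R=\lfloor R_n/4\rfloor$, so that $N(T_{4R})\le n+1$, and substitute the value of $\gamma$. ∎

## 4. Three dimensions

In this section $d=3$ and
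$$\sigma=\frac1{2(1-\gamma)}.$$
We first prove a Beurling estimate for thick arms. The exact value of the exponent $\sigma$ is essential.

**Lemma 9.** There are constants $V_0$ and $C$ with the following property. Let $V\ge V_0$ and $M\ge V^2$ be integers, and let $z\in\mathbb Z^3$. For each integer $\ell\in[V^2,M]$, let $y_\ell$ be a site with $\ell\le|y_\ell-z|<\ell+1$. Put $w_\ell=(\ell/V)^\gamma$ and $W=\bigcup_\ell B(y_\ell,w_\ell)$. Then every neighbour $z'$ of $z$ satisfies
$$h_W(z')\le C\Big(\frac{\log V}{\log M}\Big)^\sigma.$$

*Proof.* For a parameter $\Lambda\ge1$, chosen below, put
$$\lambda(\ell)=(\Lambda+\log\ell)^{\sigma-1},\qquad\varphi(\ell)=\sigma^{-1}(\Lambda+\log\ell)^\sigma.$$
Thus $\varphi'(\ell)=\lambda(\ell)/\ell$. Constants in this proof do not depend on $\Lambda$, $V$ or $M$.

Let $\beta=(1-\gamma)/2$. If $V_0$ is large, then for $\ell\ge V^2$ we have $1\le w_\ell\le\ell^\gamma\le\ell/100$ and $|(\log\lambda)'(\ell)|\le\beta/\ell$. Hence
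$$\lambda(\ell)/\lambda(k)\le\max(\ell/k,k/\ell)^\beta\qquad(k,\ell\ge V^2).\tag{10}$$
Also $\lambda(\ell)/\ell$ is decreasing. It follows that
$$\sum_{\ell=k}^M\frac{\lambda(\ell)}\ell=\varphi(M)-\varphi(k)+O(\lambda(k)),\qquad\sum_{\ell\ge k}\lambda(\ell)\frac{k+\ell^\gamma}{\ell^2}\le C\lambda(k).\tag{11}$$

Let $u_\ell$ be the uniform probability measure on $B(y_\ell,w_\ell)$. Put $U_\ell=a_3^{-1}gu_\ell$ and $U=\sum_{\ell=V^2}^M\lambda(\ell)U_\ell$. Since $U_\ell(z')=1/\ell+O(\ell^{\gamma-2})$, (11) gives
$$U(z')\ge\varphi(M)-C\varphi(V^2).\tag{12}$$

Next let $x\in B(y_k,w_k)$. We split the sum defining $U(x)$ into four ranges.

* **$\ell<k/2$.** Here $U_\ell(x)\le C/k$. By (10), the contribution is at most $C\lambda(k)$.
* **$|\ell-k|\le10w_k$.** Here $U_\ell(x)\le C/w_k$. The contribution is at most $C\lambda(k)$.
* **$k/2\le\ell\le2k$ and $j:=|\ell-k|>10w_k$.** The ball $B(y_\ell,w_\ell)$ is at distance at least $j-4w_k$ from $x$. So $U_\ell(x)\le1/j+Cw_k/j^2$. Also $\lambda(\ell)\le\lambda(k)(1+Cj/k)$. Each $j\le k$ occurs at most twice, so the contribution is at most $\lambda(k)\big(2\log(k/w_k)+C\big)$.
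* **$\ell>2k$.** Here $U_\ell(x)\le1/\ell+C(k+\ell^\gamma)/\ell^2$. By (11), the contribution is at most $\varphi(M)-\varphi(k)+C\lambda(k)$.

Now
$$2\log(k/w_k)=\sigma^{-1}\log k+2\gamma\log V,\qquad\varphi(k)=\sigma^{-1}\lambda(k)(\Lambda+\log k).$$
The terms $\sigma^{-1}\lambda(k)\log k$ cancel, leaving
$$U(x)\le\varphi(M)+\lambda(k)\big(2\gamma\log V+C_2-\Lambda/\sigma\big)$$
for some constant $C_2$. Choose $\Lambda=\sigma(2\gamma\log V+C_2)$. Then $U\le\varphi(M)$ on $W$. By (6) and (12),
$$h_W(z')\le C\varphi(V^2)/\varphi(M)\le C(\log V/\log M)^\sigma.\qquad∎$$

A slow arm is thick by Proposition 8, and a thick arm is slow by Lemma 9. We iterate these two implications, starting from the trivial speed bound.

**Proposition 10.** For all large $R$, we have $T_{2R}-T_R\ge cR(\log R)^{\sigma\eta}$.

*Proof.* Use the crossing path $z_0,\dots,z_L$ from Section 2. Put
$$\varepsilon=(\log R)^{-\sigma},\qquad M=\lfloor\sqrt R\rfloor,\qquad\theta_i=\varepsilon^\eta(t_i-t_{i-1}).$$
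The function $s\mapsto e_s(z_i)$ is nonincreasing for $s\ge t_{i-1}$. If $z_i$ is good, (4) therefore gives
$$\theta_i\ge K^{-1}\big(\varepsilon/e_{t_{i-1}}(z_i)\big)^\eta\ge\varepsilon^\eta/K.\tag{13}$$

For dyadic $V$, let
$$E_V=\{1\le i\le L:\ z_i\text{ is bad or }\theta_i<1/V\}.$$
Let $V_*$ be the least dyadic number that is at least $K\varepsilon^{-\eta}$. By (13) and Lemma 5, $|E_{V_*}|\le L/10$. Also $V_*^6\le M$ for large $R$.

We claim that there is a dyadic constant $V_1\ge4$ such that
$$|E_{V/2}|\le(1-1/V)^{-1}|E_V|+M\qquad\text{for dyadic }V\in[V_1,V_*].\tag{14}$$

Call $i$ *crowded* if $|E_V\cap(i-\ell,i]|>(1-1/V)\ell$ for some integer $1\le\ell\le i$. Take such an interval for the largest crowded index, then for the largest crowded index to the left of that interval, and so on. These intervals are disjoint and cover the crowded indices. So at most $(1-1/V)^{-1}|E_V|$ indices are crowded.

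To prove (14), it remains to show that an uncrowded index $i>M$ is not in $E_{V/2}$. Taking $\ell=1$ shows that $z_i$ is good. For $V^6\le\ell\le M$, at least $\ell/V$ indices of $(i-\ell,i]$ lie outside $E_V$. Therefore
$$\varepsilon^\eta(t_{i-1}-t_{i-\ell})=\sum_{j=i-\ell+1}^{i-1}\theta_j\ge\frac{\ell/V-1}{V}\ge\frac\ell{V^3}.\tag{15}$$

The full ancestral line of $z_i$ starts at $0$, and $|z_i|\ge R$. So it contains a site $y_\ell$ with $\ell\le|y_\ell-z_i|<\ell+1$. This site precedes $z_i$ by at least $\ell$ generations, so $y_\ell\in A(t_{i-\ell})$.

Put $w_\ell=(\ell/V^3)^\gamma$. Then $w_\ell\ge\ell^{\gamma/2}$, so $|y_\ell-z_i|^\gamma\le2w_\ell^2$. By Proposition 8 and (15),
$$h_{t_{i-1}}\le C\varepsilon\quad\text{on }W=\bigcup_{\ell=V^6}^MB(y_\ell,w_\ell).$$
Apply the strong Markov property at the hitting time of $W$, and Lemma 9 with $V^3$ in place of $V$. For every neighbour $z'$ of $z_i$ we get
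$$h_{t_{i-1}}(z')\le C\varepsilon+h_W(z')\le C\varepsilon(\log V)^\sigma.$$
Averaging over $z'$ gives the same bound for $e_{t_{i-1}}(z_i)$. By (13), $\theta_i\ge c(\log V)^{-\sigma\eta}$. This is at least $2/V$ if $V_1$ is large enough, which proves (14).

The product of $(1-1/V)^{-1}$ over dyadic $V\ge4$ is at most $2$. Iterating (14) downwards from $V_*$ gives, for large $R$,
$$|E_{V_1}|\le2\big(L/10+M\log_2V_*\big)\le L/2.$$
Hence $\varepsilon^\eta(T_{2R}-T_R)\ge\sum_i\theta_i\ge L/(2V_1)\ge R/(2V_1)$. ∎

### Proof of Theorem 1

Choose one site of $A(T_R)$ with norm in $[j,j+1)$ for each $0\le j<R$. Counting measure on these sites has potential at most $C\log R$. By (6), $\kappa_{T_R}\ge cR/\log R$. Propositions 7 and 10 give
$$N(T_{2R})\ge cR^{1+2\gamma}(\log R)^{2\gamma\sigma\eta-1}.$$

For $\eta\le1$ we have $\sigma=(1+\eta)/(2\eta)$ and $2\gamma\sigma\eta=1$. Thus
$$N(T_{2R})\ge cR^{(3+\eta)/(1+\eta)}.$$
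For $\eta>1$ we have $2\gamma\sigma\eta=\eta/(2\eta-1)$. Thus
$$N(T_{2R})\ge cR^{(\eta+1)/\eta}(\log R)^{-(\eta-1)/(2\eta-1)}.$$
Take $R=\lfloor R_n/2\rfloor$, and use $N(T_{2R})\le n+1$ and $R\le n$. ∎

## 5. The sharp discrete Makarov theorem

Constants in this section are absolute. Let $F\subset\mathbb Z^2$ be finite and connected, with diameter $\Delta\ge1$, and write $\omega=\omega_F$. Let $D$ be the infinite component of $\mathbb Z^2\setminus F$, and let $D_1$ be the set of its sites adjacent to $F$.

### Conformal preliminaries

Let $\widehat F\subset\mathbb C$ be the union of the closed unit squares centred at the sites of $F$. Let $\Omega$ be the unbounded component of its complement, and put $\delta(x)=\operatorname{dist}(x,\widehat F)$. Lattice edges between sites of $D$ lie in $\Omega\cap\{\delta\ge1/2\}$.

Let $\Psi:\Omega\to\{|w|>1\}$ be the conformal map with $\Psi(x)\sim x/\rho$ at infinity, $\rho>0$. Here $\rho$ is the logarithmic capacity of the continuum $\widehat F$, so $c\Delta\le\rho\le C\Delta$. Koebe's quarter theorem, applied to $\Psi$ and its inverse, gives
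$$\frac{|\Psi|-1}{4\delta}\le|\Psi'|\le\frac{4(|\Psi|-1)}\delta.\tag{16}$$
The Green function $u=\log|\Psi|$ is at most the Green function of the exterior of any single square of $\widehat F$. Hence $|\Psi|\le C$ on $D_1$.

### Random walk preliminaries

For the walk $S$ started at $z\in D$, let $\tau_F$ be the hitting time of $F$. Put $X=S_{\tau_F}$ and $Y=S_{\tau_F-1}$. Let $G(z,x)$ be the expected number of visits to $x$ before $\tau_F$.

We recall from [S, §14] and [LL, Chapters 4 and 6] that
$$G(x):=\lim_{z\to\infty}G(z,x)=\sum_b\omega(b)\,a(x-b)-\text{const},$$
where $a(x)=\frac2\pi\log|x|+\text{const}+O(|x|^{-2})$ is the potential kernel. The function $G$ is positive and harmonic on $D$, and zero on $F$.

Write $\mathbb P_\infty$ for the limiting law of $(Y,X)$ as $z\to\infty$. It gives mass $G(y)/4$ to each adjacent pair $(y,b)\in D_1\times F$. Let $\operatorname{Ent}_z$ denote Shannon entropy under $\mathbb P_z$. Since $X$ and $Y$ are neighbours,
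$$|\operatorname{Ent}_zX-\operatorname{Ent}_zY|\le\log4.\tag{17}$$

Let $r\ge1/2$. From a site with $\delta\le r$, the walk hits $F$ within $Cr^2$ steps with probability at least $c/\log(2+r)$, by the standard estimate for hitting a single site. If $r\le\Delta$, this probability is at least $c$, since the walk can cross $F$ by making a circuit around a nearest site of $F$.

By the Markov property, for all $z\in D$,
$$\sum_{x:\,\delta(x)\le r}G(z,x)\le\begin{cases}Cr^2\log(2+r)&\text{for all }r\ge1/2,\\ Cr^2&\text{for }1/2\le r\le\Delta.\end{cases}\tag{18}$$
Summing over scales, and then applying Fatou's lemma, gives
$$\sum_{x\in D}G(z,x)\delta(x)^{-4}\le C,\qquad\sum_{x\in D}G(x)\delta(x)^{-4}\le C.\tag{19}$$

**Lemma 11.** Let $f$ be harmonic on $\Omega$ in the continuum sense and bounded near infinity, with $|\nabla f|\le12/\delta$. Then $|\mathbb E_zf(Y)-f(z)|\le C$ for all $z\in D\cup\{\infty\}$.

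*Proof.* For $x\in D$, put $\mathcal Lf(x)=\frac14\sum_{y\in D,\,y\sim x}(f(y)-f(x))$. If $\delta(x)\ge3$, interior estimates bound the fourth derivatives of $f$ near $x$ by $C\delta(x)^{-4}$. Taylor's formula and harmonicity then give $|\mathcal Lf(x)|\le C\delta(x)^{-4}$. If $\delta(x)<3$, the same bound follows by integrating $\nabla f$ along edges.

The function $f$ is bounded on $D$. Summing the expected increments of $f(S_{\min(k,\tau_F-1)})$ gives
$$\mathbb E_zf(Y)-f(z)=\sum_{x\in D}G(z,x)\,\mathcal Lf(x).$$
Apply (19). The case $z=\infty$ follows by taking the limit. ∎

### The upper bound on entropy

**Lemma 12.** We have $\operatorname{Ent}_\infty X\le\log\Delta+C$, and $\operatorname{Ent}_zX\le\log\delta(z)+C$ for $z\in D$.

*Proof.* For $z\in D\cup\{\infty\}$, let $\Phi_z$ map $\Omega\cup\{\infty\}$ conformally onto the unit disc, with $\Phi_z(z)=0$. Put $q_z=|\Phi_z'||\Psi|^2$.

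The function $\log q_z$ is harmonic on $\Omega$ and bounded near infinity. Bieberbach's inequality gives $|\Phi_z''/\Phi_z'|\le4/\delta$. Together with (16), this gives $|\nabla\log q_z|\le12/\delta$, so Lemma 11 applies.

We have $q_\infty=|\Psi'|$ and $q_\infty(\infty)=1/\rho$. For finite $z$, the map $\Phi_z$ is a disc automorphism composed with $1/\Psi$. Hence, by (16),
$$q_z(z)=\frac{|\Psi(z)|^2|\Psi'(z)|}{|\Psi(z)|^2-1}\ge\frac1{8\delta(z)}.$$

We next show that $\sum_{y\in D_1}q_z(y)\le C$. For $y\in D_1$, choose a neighbour $b(y)\in F$. Let $v_y(x)$ be the probability that Brownian motion from $x$ first hits $\widehat F$ in the square centred at $b(y)$. Then $\sum_yv_y\le16$. Also $v_y(y)\ge1/4$, by considering the exit from the unit square centred at $y$.

Harnack's inequality in the disc, followed by Koebe's theorem, gives
$$v_y(z)\ge c(1-|\Phi_z(y)|)\ge c|\Phi_z'(y)|\ge c\,q_z(y).$$
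Summing over $y$ proves the asserted bound.

Finally, Jensen's inequality and Lemma 11 give
$$\operatorname{Ent}_zY\le-\mathbb E_z\log q_z(Y)+\log\sum_{y\in D_1}q_z(y)\le-\log q_z(z)+C.$$
Now use (17). ∎

### Proof of Theorem 4

It remains to bound $\operatorname{Ent}_\infty Y$ from below. Put $f=\log(G/u)$ on $D$. For large $N$, let $D^N=D\cap[-N,N]^2$, and consider
$$\Sigma_N=\frac14\sum_{y\in D^N}\ \sum_{x\in D,\,x\sim y}G(x)\big(f(y)-f(x)\big).$$
The inequality $\log t\le t-1$ gives
$$G(x)\big(f(y)-f(x)\big)\le G(y)\frac{u(x)}{u(y)}-G(x).$$
Since $G$ is discrete harmonic on $D$ and zero on $F$,
$$\Sigma_N\le\sum_{y\in D^N}G(y)\Big(\frac14\sum_{x\in D,\,x\sim y}\frac{u(x)}{u(y)}-1\Big).$$

The bracket is at most $C\delta(y)^{-4}$. For $\delta(y)\ge3$ this follows from Taylor's formula, because the positive harmonic function $u$ has fourth derivatives at most $Cu(y)\delta(y)^{-4}$ near $y$. For $\delta(y)<3$ it follows from Harnack's inequality along edges. So $\Sigma_N\le C$ by (19).

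On the other hand, regrouping the terms of $\Sigma_N$ and using harmonicity of $G$ gives
$$\Sigma_N=\mathbb E_\infty f(Y)+\frac14\sum_{\substack{y\in D^N,\ x\in D\setminus D^N\\ x\sim y}}\big(G(y)f(y)-G(x)f(x)\big).$$
At infinity, $G/u\to2/\pi$. Once $N$ is large, depending on $F$, both $G$ and $u$ change by at most $2/N$ across each edge in the last sum. Hence $G\log(G/u)$ changes by at most $C/N$ across each of these $4(2N+1)$ edges. We conclude that $\mathbb E_\infty f(Y)\le C$.

For $y\in D_1$ we have $\mathbb P_\infty(Y=y)\le G(y)$. By (16), also $u(y)\le|\Psi(y)|-1\le2|\Psi'(y)|$. Therefore
$$\operatorname{Ent}_\infty Y\ge-\mathbb E_\infty\log G(Y)\ge-\mathbb E_\infty\log|\Psi'(Y)|-C\ge\log\rho-C.$$
The last step is Lemma 11 applied to $\log q_\infty$. Together with (17) and Lemma 12, this proves Theorem 4. ∎

## 6. Growth in the plane

Keep the notation of Section 5. We use the discrete Beurling estimate ([K1]; [L1, §2.5]; [LL, §6.8]) in two forms:

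* $\max\omega\le C\Delta^{-1/2}$.
* If $b\in F$ and $2\le r\le\Delta/4$, a walk started next to $b$ leaves $B(b,r)$ before hitting $F$ with probability at most $Cr^{-1/2}$.

The endpoint $\eta=2$ needs one more inequality, suggested by the Fejér–Riesz inequality for the Hardy space $H^1$.

**Proposition 13.** $\sum_b\omega(b)^2\ge c\,(\max\omega)^2\log\Delta$.

*Proof.* We may assume $\Delta\ge16$. Put $v(x)=\mathbb E_x[\omega(X)^{1/2}]$ on $D$, and $v=\omega^{1/2}$ on $F$. Let $Z=\sup_{k\le\tau_F}v(S_k)^2$. By Doob's inequality,
$$\limsup_{x\to\infty}\mathbb E_xZ\le4\sum_b\omega(b)^2.\tag{20}$$

Let $z\in D$ satisfy $\delta(z)\le\Delta/2$, and put $Q=B(z,\delta(z)/2)\subset D$. By Harnack's inequality, $\sum_{x\in Q}G(x)\ge c\delta(z)^2G(z)$. By (18), the expected number of visits to $Q$ before $\tau_F$ is at most $C\delta(z)^2$ from any starting point. Hence
$$\liminf_{x\to\infty}\mathbb P_x(S\text{ hits }Q\text{ before }F)\ge cG(z).\tag{21}$$

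The strong Markov property and Harnack's inequality now give $\omega(b)\ge cG(z)\mathbb P_z(X=b)$ for every $b$. By Jensen's inequality and Lemma 12,
$$v(z)^2\ge cG(z)\exp(-\operatorname{Ent}_zX)\ge cG(z)/\delta(z).$$
By Harnack's inequality, the same lower bound holds for $v^2$ throughout $Q$. So (21) implies
$$\liminf_{x\to\infty}\mathbb P_x\big(Z\ge cG(z)/\delta(z)\big)\ge cG(z).\tag{22}$$

Let $\omega$ attain its maximum $\omega_*$ at $b$. Some neighbour $y\in D$ of $b$ has $G(y)\ge\omega_*$. Take $j\ge1$ with $4^j\le\Delta/4$. Stop the martingale $G(S_k)$, started at $y$, when the walk hits $F$ or leaves $B(b,4^j)$. The Beurling estimate yields a site $z\in D$ with
$$\delta(z)\le4^j+1,\qquad G(z)\ge c\,2^j\omega_*.$$
By (22),
$$\liminf_{x\to\infty}\mathbb P_x\big(Z\ge c\,2^{-j}\omega_*\big)\ge c\,2^j\omega_*.$$
Integrate the tail of $Z$ over the disjoint intervals $(c2^{-j-1}\omega_*,\,c2^{-j}\omega_*]$. Each $j$ contributes at least a constant times $\omega_*^2$. There are at least $c\log\Delta$ values of $j$, so (20) completes the proof. ∎

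### Proof of Theorem 3

For $t\in[T_R,T_{2R}]$, the connected set $F=\overline{A(t)}$ has diameter comparable to $R$. By Jensen's inequality and Theorem 4,
$$\sum_b\omega(b)^\eta\ge\exp\Big((\eta-1)\sum_b\omega(b)\log\omega(b)\Big)\ge cR^{1-\eta}.$$
With the Beurling estimate, this bounds all rates $p_t(x)$ by $CR^{\eta/2-1}$. For $\eta=2$, Proposition 13 bounds them by $C/\log R$. By (5), for large $R$,
$$T_{2R}\ge cR^{2-\eta/2}\quad(0<\eta<2),\qquad T_{2R}\ge cR\log R\quad(\eta=2).$$

In the plane the total rate is $1$, so $N(t)/t\to1$ almost surely. The same lower bounds therefore hold for $N(T_{2R})$.

Take $R=\lfloor R_n/2\rfloor$. For $\eta<2$ we get $R_n\le Cn^{2/(4-\eta)}$. For $\eta=2$ we get $R_n\log R_n\le Cn$. Since $R_n\ge c\sqrt n$, this gives $R_n\le Cn/\log n$. ∎
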